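\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Hodge classes for base change of modular forms}
\author{Claude}
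\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a newform of even weight $k\ge4$ and trivial character, and let $F$ be a totally real field. Suppose that the base change of $f$ to $F$ occurs on a Shimura curve. The Tate conjecture predicts that the motives of $f$ on the modular curve and on the Shimura curve are related by an algebraic cycle. We prove that they are related by a Hodge class with coefficients in the Hecke field of $f$, and that this class is Galois invariant at an explicit set of primes of positive density. The proof expresses the Galois action in a Hodge basis through critical $L$-values, and continues Faltings' theorem from weight two along the eigencurve.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Langlands functoriality often makes one Galois representation appear in the cohomology of two different Shimura varieties. By the Tate conjecture, the resulting isomorphism should come from an algebraic cycle. In particular it should be rational in Betti cohomology and respect the Hodge structures. For $H^1$ with constant coefficients this follows from Faltings' isogeny theorem \cite{Fal}.

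Ichino and Prasanna \cite{IP} raised the problem of going beyond this case. Using a theta correspondence, they realized the Jacquet--Langlands transfer by a Hodge class, which is Galois invariant if Kottwitz's conjecture holds. Their two Shimura varieties are attached to the same totally real field. Here we treat base change from $\Q$ to an arbitrary totally real field, for which no theta kernel is known in general.

\medskip

Let $f$ be a newform of even weight $k\geq4$ on $\Gamma_0(N)$, with Hecke field $E$. Let $F\subset\R$ be a totally real field and let $B$ be a quaternion algebra over $F$ which is split at the given real place and at no other. Assume that the base change of $f$ transfers to $B$. Such a $B$ always exists if $[F:\Q]$ is odd. Then $f$ cuts out $E$-Hodge structures $V$ and $V_B$ of rank two from the cohomology of the modular curve and of the Shimura curve of $B$. For each prime $\lambda$ of $E$ there is a $\Gal(\overline\Q/F)$-isomorphism $V\otimes E_\lambda\to V_B\otimes E_\lambda$, unique up to a scalar. This is the Tate class of base change.

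We prove that \emph{there is an isomorphism of $E$-Hodge structures $\xi:V\to V_B$ which induces this Tate class at a set of primes of positive density.}

To describe the set, let $m$ be the product of the odd primes dividing the degree of the Galois closure of $F$. Let $p\nmid 2N$ be unramified in $E$ and totally split in $F$, and let $\lambda\mid p$. Then $\xi$ is Galois equivariant at $\lambda$ as soon as $\mathrm N\lambda-1$ is prime to $m$. Without this last condition, $\xi$ becomes equivariant once it is multiplied by an $m$-th root of unity on one eigenline of complex conjugation. This is Theorem \ref{main}. For example, if $f$ is Ramanujan's $\Delta$ and $F=\Q(\cos\frac{2\pi}7)$, the Tate class is a Hodge class for every $p\equiv8,20\pmod{21}$.

To our knowledge, for $F\ne\Q$ and $f$ without complex multiplication, no such statement was known at even one prime. We do not reach all primes, and we do not construct an algebraic cycle; see Section \ref{remarks}.

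\medskip

The argument runs as follows. Complex conjugation and the Hodge line determine a basis of $V\otimes\C$ up to a scalar, and likewise for $V_B$. After identifying $\overline\Q_p$ with $\C$, we must show that a Galois element $\sigma$ has the same off-diagonal entries $c(\sigma)$ and $c_B(\sigma)$ in these two bases. Let $f$ vary on the eigencurve. Neither entry is known to be $p$-adically analytic. However, modular symbols and Waldspurger's formula show that each is an analytic function times a ratio of critical $L$-values, over $\Q$ for $c$ and over $F$ for $c_B$. Inductivity of $L$-functions compares the two ratios, and shows that $(c_B/c)^m$ is meromorphic. It equals $1$ at the points of weight two, by Faltings' theorem, and these points are Zariski dense by the halo theorem.

Period relations were used to compare Hodge structures by Oda and by Murty and Ramakrishnan. They are discussed in \cite[\S1.1]{IP}, where it is considered unlikely that they can give Galois equivariance. They do give it here because we prove them modulo $p$-adic analytic functions, rather than modulo algebraic numbers.

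Several of our tools have earlier models. The factorization of periods over the real places, conjectured by Shimura, was studied by Hida \cite{Hid} and Yoshida \cite{Yos}, and Lemma \ref{factor} adapts Hida's use of quadratic extensions of mixed signature. Periods over two fields are compared through the inductivity of $L$-functions in \cite{Hid,Lin}, and in $p$-adic families in \cite{BW}. Passing to weight two near the boundary of the eigencurve is an idea of Pottharst and Xiao \cite{PX}. Our evaluation maps and pairing are variants of those in \cite{BW,Bel,BD}.

\section{Motives on Shimura curves}

\subsection{Notation}

We keep $f,k,N,E,F,B,m$ as above and write $k=2j+2$. Let $d=[F:\Q]$, let $v_0$ be the given real place of $F$, and let $\widetilde F$ be the Galois closure of $F$. Let $G_B$ be the adjoint group of $B^\times$. We assume $B\ne M_2(\Q)$, since otherwise there is nothing to prove.

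Write $a(y)=\sm y001$ and $n(b)=\sm1b01$. Let $W_j$ be the space of homogeneous polynomials of degree $2j$ in the row vector $(X,Y)$, with $(\gamma\varphi)(X,Y)=\det(\gamma)^{-j}\varphi((X,Y)\gamma)$. Automorphic $L$-functions have center $1/2$. Whittaker models are taken with respect to the standard additive character composed with the trace.

Let $\pi$ be the representation of $\PGL_2(\A_\Q)$ attached to a newform of even weight at least $2$. By Dieulefait \cite[Theorem 1.2]{Die}, it has a cuspidal base change $\pi_K$ to every totally real field $K$. By Langlands \cite{Lan}, it then has a base change to every quadratic extension of $K$. The latter is cuspidal if the extension ramifies at a finite place where $\pi_K$ does not. All these representations are tempered.

\subsection{Realizations}

Suppose that $\pi_F$ has a Jacquet--Langlands transfer $\pi^B$ to $G_B$. The Shimura curves
\[
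G_B(F)\backslash(\C\smallsetminus\R)\times G_B(\A_{F,f})/U
\]
have canonical models over $F$. If $\pi$ has weight $2j+2$, the representation $W_j^{\otimes d}$ of $\operatorname{Res}_{F/\Q}G_B$ is defined over $\Q$ and gives a local system on them. Let $V_B(\pi)$ be the multiplicity space of the finite part of $\pi^B$ in the parabolic $H^1$ of this tower. It has dimension two and is defined over the Hecke field of $\pi$. The same construction for $M_2(\Q)$ gives $V(\pi)$. We use three standard facts.

\begin{enumerate}
\item At each embedding of the Hecke field, the holomorphic forms give a line in $V_B(\pi)\otimes\C$. This line and its complex conjugate form the Hodge decomposition.
\item The $\lambda$-adic realizations of $V(\pi)$ and $V_B(\pi)$ are isomorphic, absolutely irreducible representations of $\Gal(\overline\Q/F)$ \cite{Car}.
\item Complex conjugation in $\Gal(\overline\Q/F)$ acts by the involution $s$ induced by $\tau\mapsto\bar\tau$ on $\C\smallsetminus\R$ \cite{MS}. It exchanges the two Hodge lines.
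\end{enumerate}

\subsection{The invariant}\label{invariant}

Fix a prime $p$ and an isomorphism $\iota:\overline\Q_p\to\C$. The Galois group then acts on $V(\pi)\otimes\C$. Choose a basis $e^+,e^-$ such that $se^\pm=\pm e^\pm$ and $e^++e^-$ is holomorphic. It is unique up to a common scalar. For $\sigma\in\Gal(\overline\Q/F)$, let $c(\pi,\sigma)$ be the coefficient of $e^-$ in $\sigma e^+$. Define $e_B^\pm$ and $c_B(\pi,\sigma)$ in the same way.

The Galois isomorphism commutes with $s$. We can therefore scale it so that $e^+\mapsto e_B^+$ and $e^-\mapsto A(\pi)e_B^-$, with $A(\pi)\in\C^\times$. Thus
\begin{equation}\label{defA}
c_B(\pi,\sigma)=A(\pi)\,c(\pi,\sigma).
\end{equation}

\begin{lem}\label{faltings}
If $\pi$ has weight two, then $A(\pi)=1$.
\end{lem}

\begin{proof}
Using Hecke projectors, extend the Galois isomorphism to a Galois map between the groups $H^1(\cdot,\overline\Q_p)$ of the two complete curves at some finite level. By \cite{Fal} this map is a linear combination of homomorphisms between their Jacobians. After applying $\iota$, it therefore preserves holomorphic forms.
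\end{proof}

Until Section \ref{application} we fix $\iota$, and we assume that $p\nmid2N$ is unramified in $E$ and totally split in $F$, hence in $\widetilde F$. We normalize $v_p(p)=1$.

\section{The eigencurve}

\subsection{Points of weight two}

We use the halo theorem of Diao and Yao \cite[Theorem 1.2]{DY}: over a sufficiently thin boundary annulus of weight space, with parameter $T$, the eigencurve is a disjoint union of finite flat covers, and on each of them the slope of $U_p$ is a constant multiple of $v_p(T)$. For components which are square-integrable at some prime, this is due to Liu, Wan and Xiao \cite{LWX}.

We also use the extension of the eigencurve across $p=0$ \cite{AIP,JN1}. It is a pseudorigid curve, finite over the spectral curve of $U_p$. For normalization and irreducible components of such spaces, see \cite[\S2]{JN2}. We enlarge the finite extension of $\Q_p$ over which we work whenever necessary.

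\begin{prop}\label{curve}
There exist a connected normal pseudorigid curve $\cC$, a continuous character $\kappa:\Z_p^\times\to\cO(\cC)^\times$, a unit $\alpha\in\cO(\cC)^\times$, functions $t_\ell$ for $\ell\nmid Np$, and an infinite set $\Sigma=\{x_0,x_1,\dots\}$ of $\overline\Q_p$-points with the following properties.
\begin{enumerate}
\item For $x\in\Sigma$ there is a cuspidal representation $\pi_x$ of $\PGL_2(\A_\Q)$, of tame conductor dividing $N$, on which the double coset of $a(\ell)$ has eigenvalue $t_\ell(x)$.
\item $\pi_{x_0}$ is attached to $f$, and $\kappa_{x_0}(z)=z^j$. The number $\alpha(x_0)$ is a simple root of $X^2-a_p(f)X+p^{k-1}$, of valuation at most $(k-1)/2$.
\item For $i\ge1$, the character $\kappa_{x_i}$ has finite order and conductor $p^{r_i}$, where $2\le r_1<r_2<\cdots$. The representation $\pi_{x_i}$ is the twist by $\kappa_{x_i}^{-1}$ of a form of weight two and character $\kappa_{x_i}^2$. Its $U_p$-eigenvalue is $\alpha(x_i)$, of valuation less than $1$.
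\item $\Sigma$ lies in a quasi-compact open subset of $\cC$.
\item If $\pi_{x_0,\ell}$ is square-integrable, then $\pi_{x,\ell}\cong\pi_{x_0,\ell}$ for all $x\in\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
The Hecke polynomial has distinct roots, because $\sqrt p\notin E$. A root of smallest valuation defines a point of the eigencurve of tame level $N$. Let $\cC^\circ$ be the normalization of an irreducible component through it, and let $x_0$ be a point above it. The tame character is trivial on $\cC^\circ$. Since $p$ is odd, the weight has a square root $\kappa$ with $\kappa_{x_0}=z^j$. Put $T=\kappa(\exp p)-1$ and $t_\ell=\kappa(\ell)^{-1}T_\ell$, and let $\alpha$ be the eigenvalue of $U_p$. Let $\cC$ be the connected component of the normalized extended eigencurve which contains $\cC^\circ$.

The image of $\cC^\circ$ in its weight disc is Zariski open \cite[Proposition 6.4.2]{Che}. By the halo theorem, $\cC^\circ$ has a part which surjects onto a boundary annulus and on which $v_p(\alpha)\le h\,v_p(T)$, for some integer $h$. Choose the $x_i$ in this part, above finite order characters of increasing conductor. They lie in the quasi-compact open set defined by $|p|\le|T|$ and $|T|^h\le|\alpha|$, which gives (4).

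Their slopes tend to $0$, so almost all of them are classical \cite{Col}. Only finitely many are Eisenstein. Otherwise $T_\ell=1+\ell\kappa(\ell)^2$ would hold on $\cC$ for $\ell\equiv1\pmod N$, $\ell\neq p$, which is false at $x_0$. Discarding finitely many points gives (1)--(3).

For (5), let $t$ be the Galois pseudocharacter on $\cC^\circ$, twisted to have constant determinant. Its restriction to inertia at $\ell$ is constant \cite[Lemma 7.8.17]{BC}. If $\pi_{x_0,\ell}$ is supercuspidal, this leaves at most two possibilities for the restriction to the Weil group at any point. That restriction is then constant by connectedness. If $\pi_{x_0,\ell}$ is special, inertia has infinite image at $x_0$. It therefore has infinite image in the representation with trace $t$ over the completed local ring at $x_0$. So on the Weil group $t$ is identically the trace of the parameter of $\pi_{x_0,\ell}$. Since $\pi_{x,\ell}$ is generic, it is isomorphic to $\pi_{x_0,\ell}$.
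\end{proof}

\subsection{Equivalence of sequences}\label{equiv}

Consider the functions $u:\Sigma\to\C=\overline\Q_p$ which are nonzero at $x_0$ and at almost all $x_i$. We write $u\sim u'$ if some meromorphic function on $\cC$, invertible at $x_0$, agrees with $u/u'$ at $x_0$ and at almost all $x_i$. The equivalence classes form a group $\mathcal G$. A \emph{constant} will always mean a nonzero number independent of $x\in\Sigma$.

The ring of a connected affinoid of $\cC$ is a Dedekind domain. By Proposition \ref{curve}(4), a nonzero meromorphic section of a line bundle therefore has finitely many zeros and poles in $\Sigma$. This has two consequences.

\begin{lem}\label{identity}
If $u\sim1$ and $u(x_i)=1$ for almost all $i$, then $u(x_0)=1$.
\end{lem}

\begin{lem}\label{period}
Let $\cN$ be a line bundle on $\cC$, with a nonzero vector $[x]$ in each fiber above $\Sigma$. Let $\cP:\cN\to\cO_\cC$ be nonzero at $x_0$. Then $x\mapsto\cP([x])$ defines an element of $\mathcal G$, which does not depend on $\cP$.
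\end{lem}

We call this element the \emph{period} of the vectors $[x]$. It is multiplicative in tensor products.

\section{Overconvergent cohomology}

\subsection{Distributions}

The character $\kappa$ takes values in $\Lambda=\Z_p[[T]]$. Put $\fm=(p,T)$. Let $\Delta$ be the monoid of matrices $\gamma=\sm abcd\in M_2(\Z_p)$ with $a\in\Z_p^\times$, $p\mid c$ and $\det\gamma\neq0$. It acts on functions on $\Z_p$ by
\[
(\gamma\varphi)(z)=\kappa\Big(\frac{(a+cz)^2}{\det_0\gamma}\Big)\,\varphi\Big(\frac{b+dz}{a+cz}\Big),
\]
where $\det_0$ is the unit part of the determinant. Scalars act trivially, so the Iwahori subgroup $I\subset\PGL_2(\Q_p)$ acts. Put $\delta_i=\sm1i0p$ for $0\le i<p$.

For $e=1,2$, write $\kappa(a+cz)^e\binom{(b+dz)/(a+cz)}{n}=\sum_lP_{l,n}\binom zl$. By \cite[Proposition 3.14]{LWX},
\begin{equation}\label{lwx}
P_{l,n}\in\fm^{\max(l-n,0)},\qquad\text{and}\qquad P_{l,n}\in\fm^{\max(l-\lfloor n/p\rfloor,0)}\ \text{ if }p\mid d .
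\end{equation}

Cover $\cC$ by connected affinoids whose ring $R$ has a ring of definition $R_0$ with $\fm R_0=\varpi R_0$, where $\varpi\in\{p,T\}$. As in \cite{JN1}, let $D_R$ be the Banach module of sequences $\mu=(\mu_n)$ in $R$ which tend to $0$. We regard $\mu_n$ as the value of a distribution on $\varpi^n\binom zn$. Thus $\mu$ can be evaluated on any function whose $n$-th Mahler coefficient lies in $\varpi^nR_0$ for all $n$.

By \eqref{lwx}, $\Delta$ acts on $D_R$ on the right with norm at most $1$. If $p\mid d$, then
\begin{equation}\label{compact}
|(\mu\gamma)_n|\le|\varpi|^{\,n-\lfloor n/p\rfloor}\,\|\mu\| ,
\end{equation}
so $\gamma$ acts compactly. These modules are compatible with restriction. Let $D_x$ be the specialization at a point $x$.

We need the test functions
\[
\varphi_\nu(z)=\kappa(1+pz)^{1+\nu}\quad(\nu=0,1),\qquad \Phi(z,z')=\kappa(1+p^3zz')^2 .
\]
Put $w=\sm0{-1}{p^3}0$.

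\begin{lem}\label{test}
The function $\varphi_\nu$ defines a linear form on $D_R$, and $\Phi$ defines a bilinear form, both of norm at most $1$. For $t\in1+p\Z_p$, the element $\delta_1a(t)\delta_1^{-1}\in I$ multiplies $\varphi_\nu$ by $\kappa(t)^{-\nu}$. For $\gamma\in I$ with $p^3\mid c$, the pair $(\gamma,w\gamma w^{-1})$ fixes $\Phi$.
\end{lem}

\begin{proof}
The bound for $\varphi_\nu$ is \eqref{lwx} with $n=0$. The same estimate, applied in each variable, puts the Mahler coefficient of index $(l',n')$ of $\kappa(1+pzz')^2$ in $\fm^{\max(l',n')}$. Now substitute $(pz,pz')$ and use the second half of \eqref{lwx}. Since $\max(l',n')\ge(l'+n')/p$, the coefficient of index $(l,n)$ of $\Phi$ lies in $\fm^{l+n}$. The transformation laws follow by substitution from $\delta_1a(t)\delta_1^{-1}=\sm t{(1-t)/p}01$ and $w\gamma w^{-1}=\sm d{-c/p^3}{-p^3b}a$.
\end{proof}

Let $C_{x_0}$ be the space of polynomials in $z$ of degree at most $2j$. For $i\ge1$, let $C_{x_i}$ be the space of functions on $\Z/p^{r_i-1}$. These spaces are stable under $\Delta$. At $x\in\Sigma$ we have $\varphi_\nu\in C_x$ and $\Phi\in C_x\otimes C_x$.

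\begin{lem}\label{kernel}
Restriction $D_x\to C_x^\vee$ is surjective. On its kernel, every $\gamma\in\Delta$ with $p\mid d$ has norm at most some fixed number less than $|\alpha(x)|$.
\end{lem}

\begin{proof}
Put $n_0=\dim C_x$. At $x_0$ we take $\varpi=p$. The kernel is defined by $\mu_n=0$ for $n<n_0=k-1$. Now use \eqref{compact} and $n_0-\lfloor n_0/p\rfloor>n_0/2$.

At $x_i$ we take $\varpi=T$, and identify $\mu$ with the restricted power series $\sum\mu_nZ^n$. For $\zeta^{n_0}=1$, the value of $\mu$ on $\zeta^z$ is the value of this series at $(\zeta-1)/T$, which is integral. So restriction is surjective, and its kernel is generated by a monic integral polynomial of degree $n_0$. An element of the kernel therefore attains its norm at some index $n\ge n_0$. By \eqref{compact}, $\gamma$ has norm at most $|T|^{n_0-n_0/p}=|p|$ on the kernel.
\end{proof}

Put $j(x_0)=j$ and $j(x_i)=0$ for $i\geq1$. As an $I$-module, $C_x=W_{j(x)}\otimes C_x^{\rm sm}$ with $C_x^{\rm sm}$ smooth. Here $C^{\rm sm}_{x_0}$ is trivial and $C^{\rm sm}_{x_i}=C_{x_i}$. On $\Hom_I(C_x^{\rm sm},\pi_{x,p})$ we have the operator
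\[
(Uu)(\varphi)=p^{j(x)}\sum_i\delta_i^{-1}u(\delta_i\varphi).
\]
Its generalized eigenspace for $\alpha(x)$ is a line. At $x_0$ this is because $\alpha(x_0)$ is a simple root. At $x_i$, the module $C_{x_i}$ is induced from a character of a conjugate of $\Gamma_0(p^{r_i})$. By Frobenius reciprocity, the whole space is then the line of newvectors of the form of character $\kappa_{x_i}^2$. We fix a generator $u_x$ of this line.

\subsection{Line bundles of eigenclasses}\label{bundles}

Call a field \emph{admissible} if it is a subfield of $\widetilde F$, or a quadratic extension of such a subfield which is split above $p$ and ramified at some finite place not dividing $Np$. For such a field $K$, all the $\pi_{x,K}$ exist and are cuspidal. We work in two settings:
\begin{itemize}
\item[(I)] $K$ is admissible, $G=\PGL_2$, and $q$ is the number of infinite places of $K$;
\item[(II)] $K=F$, $G=G_B$, and $q=1$.
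\end{itemize}
Let $\Pi_x$ be $\pi_{x,K}$ in (I) and $\pi_x^B$ in (II). The latter exists by Proposition \ref{curve}(5). Identify $G(K_\fp)$ with $\PGL_2(\Q_p)$ for each $\fp\mid p$.

Let $S$ be a finite set of primes containing those which divide $2Np$ or ramify in the fields and characters under consideration. Call a place of $K$ \emph{tame} if it lies above $S\smallsetminus\{p\}$. At each tame place $v$ we choose a maximal torus $T_v\subset G(K_v)$ and a character $\chi_v$ of $T_v$ of order at most two. They determine a line in $\Pi_{x,v}$, as follows.

\begin{itemize}
\item If $T_v$ is split, we make it diagonal and take the line of the Kirillov function $\chi_v1_{\cO_v^\times}$. In (I) we always make this choice, with $\chi_v=1$.
\item If $T_v$ is not split, we take its $\chi_v$-eigenspace. We require either that $v\nmid N$, or that $B_v$ is a division algebra and the eigenspace is nonzero at $x_0$. In the first case $\Pi_{x,v}$ is an unramified principal series, whose restriction to $T_v$ is $C^\infty(T_v)$. In the second case $\Pi_{x,v}$ is independent of $x$, and the eigenspace is a line by multiplicity one.
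\end{itemize}

In each case the line is the image of an idempotent measure $e_v$, supported on a compact subgroup and independent of $x$. In the split case, $e_v$ combines the $\chi_v$-projector of $a(\cO_v^\times)$ with the measure on $n(K_v)$ which multiplies Kirillov functions by $1_{\cO_v^\times}$.

A single open subgroup $U_v$ fixes these lines for all $x$. In the split case this holds because the conductors are bounded and the line is obtained from the newvector by a fixed measure. In the nonsplit cases it follows from the descriptions above. We take $U_v$ small and normalized by the support of $e_v$.

Let $U$ be the product of these $U_v$, of $I$ at each $\fp\mid p$, and of maximal compact subgroups elsewhere. We may assume that $U$ is neat. Put
\[
Y=G(K)\backslash G(\A_K)/U K_\infty^0,
\]
where $K_\infty^0$ is maximal compact connected. The module $\mathbf D_R=\widehat\bigotimes_{\fp\mid p}D_R$ defines a local system on $Y$.

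Choose a sign $\varepsilon_v$ at each real place where $G$ is split, and let $s_v$ be right translation by $a(-1)$ there. A class $c\in H^*_c(Y,\mathbf D_R)$ is an \emph{eigenclass} if
\[
T_vc=t_vc\ \ (v\text{ outside }S),\qquad U_\fp c=\alpha c,\qquad s_vc=\varepsilon_vc,\qquad (Me_v)c=Mc .
\]
Here $T_v$ denotes the spherical Hecke operator, and $t_v$ is the polynomial in $t_\ell$ given by unramified base change. The operator $U_\fp$ is given by $(U_\fp c)(g)=\sum_i c(g\delta_i^{-1})\delta_i$, and $M$ is an integer which clears the denominators of the $e_v$.

\begin{lem}\label{control}
For $x\in\Sigma$, the corresponding generalized eigenspace in $H_c^i(Y,\mathbf D_x)$ vanishes for $i<q$. For $i=q$ it is a line, and maps isomorphically onto the eigenspace with coefficients $\bigotimes_\fp C_x^\vee$.
\end{lem}

\begin{proof}
Compute cohomology with a finite triangulation of the Borel--Serre compactification, relative to its boundary. Filter the kernel of $\mathbf D_x\to\bigotimes C_x^\vee$ so that each graded piece has the kernel of Lemma \ref{kernel} as its factor at some $\fp$. On the cochains of that piece, $U_\fp$ has a lift of norm less than $|\alpha(x)|$. Hence $U_\fp-\alpha(x)$ is invertible on its cohomology. We may therefore replace $\mathbf D_x$ by $\bigotimes C_x^\vee$.

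By \cite{Har} and strong multiplicity one, only $\Pi_x$ contributes to the generalized eigenspace. Its contribution is the tensor product of the archimedean relative Lie algebra cohomology, the lines $\C u_x$, the tame lines and the spherical lines. The first factor vanishes below degree $q$. In degree $q$ it has dimension one for each $\varepsilon$.
\end{proof}

\begin{prop}\label{line}
The eigenclasses of degree $q$, modulo torsion, form a line bundle $\cN^\varepsilon$ on $\cC$. For every $x\in\Sigma$, specialization identifies its fiber with the line of Lemma \ref{control}.
\end{prop}

\begin{proof}
By \eqref{compact}, the operator $\prod_\fp U_\fp$ lifts to a compact endomorphism of the cochain complex. Locally on $\cC$, this complex has a slope decomposition \cite[\S\S2.2--2.3]{JN1}. It is thus the sum of a complex $C^\bullet$ of finite projective $R$-modules and a complex on which $\prod U_\fp-\alpha^{[K:\Q]}$ is invertible. The decomposition commutes with base change, and the eigenclasses lie in $H^*(C^\bullet)$. They therefore form a coherent sheaf. Modulo torsion it is locally free, of constant rank.

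One of these affinoids contains infinitely many $x_i$. Outside finitely many of its closed points, both cohomology and the formation of eigenspaces commute with specialization. So the rank is one, by Lemma \ref{control}.

Now let $x\in\Sigma$ be arbitrary, with uniformizer $t$. Localize $H^q(C^\bullet)$ at $x$ and at the eigenvalues in question. Its $t$-torsion is a quotient of the generalized eigenspace in $H_c^{q-1}(Y,\mathbf D_x)$, which is zero. So the localization is torsion-free, and the eigenclasses form a saturated submodule of it. Its reduction modulo $t$ injects into $H^q_c(Y,\mathbf D_x)$. A local generator of $\cN^\varepsilon$ therefore has nonzero specialization.
\end{proof}

\subsection{Toric periods and pairings}\label{functionals}

Choose a character $\eta_0$ of $\A_\Q^\times/\Q^\times$ of order at most two, trivial on $\Q_p^\times$, whose sign at infinity is $\kappa(-1)$. Put
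\[
\theta(y)=\eta_0(y)\,\kappa\big(y_p\,|y_f|\operatorname{sgn}y_\infty\big).
\]
This is a $\Lambda$-valued id\`ele class character. It is trivial on $\R^\times$ and equals $\kappa$ on $\Z_p^\times$. Let $\theta_x$ be the complex Hecke character attached to its specialization at $x$. Thus $\theta_{x_0}=\eta_0|\cdot|^j$, and $\theta_{x_i}$ has finite order for $i\ge1$. We use the same letters for the composites with norm maps.

Let $T\subset G$ be a maximal torus. In (I) it is the diagonal torus. In (II) it is split at $v_0$ and above $p$, and we choose the local splittings so that it is diagonal there. Let $\chi$ be a finite order character of $T(K)\backslash T(\A_K)$ which is trivial above $p$. Take $\nu\in\{0,1\}$ in (I), and $\nu=0$ in (II). Let $g\in G(\A_{K,f})$ be $\delta_1^{-1}$ above $p$ and $1$ outside $S$.

The map $t\mapsto tg$ gives a proper map to $Y$ from an oriented $q$-dimensional manifold, namely the quotient of $T(K)\backslash T(\A_K)$ by a small level subgroup and by the maximal compact connected subgroup at infinity. By Lemma \ref{test}, the rule
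\[
\mu\longmapsto\chi(t)\,\theta(t)^\nu\,\mu(\textstyle\bigotimes_\fp\varphi_\nu)
\]
maps the pullback of $\mathbf D_R$ to the constant sheaf $R$. Integration gives
\begin{equation}\label{toric}
\cP_{\chi,\nu}:\cN^\varepsilon\longrightarrow\cO_\cC .
\end{equation}

Next, let $Y'\to Y$ be the cover of level $\Gamma_0(p^3)$ at every $\fp$. Right translation by $w$ at these places gives a second map $Y'\to Y$. By Lemma \ref{test} we can define
\[
[c,c']=\int_{Y'}({\textstyle\bigotimes_\fp}\Phi)(c\cup w^*c')\in R
\]
whenever $K$ is totally real, since $\dim Y=2q$ in that case.

Suppose finally that $Y$ is a modular curve or a Shimura curve, and let $\sigma\in\Gal(\overline\Q/F)$. Let $\mathbf D_{R_0}$ be the unit ball of $\mathbf D_R$. By \eqref{lwx}, the quotient $\mathbf D_{R_0}/\varpi^n$ is a discrete torsion module for $\prod_\fp I$. It defines a direct limit of finite \'etale local systems on the canonical model, so $\sigma$ acts $R_0$-linearly on its cohomology. For integral classes, this defines $[\sigma c,c']$ modulo every $\varpi^n$, and hence in $R_0$. We obtain maps
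\begin{equation}\label{pairings}
[\,\cdot\,,\cdot\,],\ \ [\sigma\,\cdot\,,\cdot\,]:\ \cN^\varepsilon\otimes\cN^{\varepsilon'}\longrightarrow\cO_\cC .
\end{equation}

At $x\in\Sigma$ the test functions are classical. So \eqref{toric} and \eqref{pairings} specialize to the same constructions with coefficients $\bigotimes C_x^\vee$, where $\sigma$ acts through $V(\pi_x)$ or $V_B(\pi_x)$.

\section{Period relations along the eigencurve}

\subsection{Local factors}

For Whittaker functions on $\PGL_2(K_v)$, put
\[
Z(W,\mu)=\int W(a(y))\mu(y)\,d^\times y,\qquad
\langle W,W'\rangle=\int W(a(y))\,W'(a(-y))\,d^\times y .
\]
The second form is invariant. If $\mu^2=1$, then
\begin{equation}\label{split}
\int\langle a(t)W,W\rangle\,\mu(t)\,d^\times t=\mu(-1)\,Z(W,\mu)^2 .
\end{equation}
All the integrals below converge, by temperedness.

\smallskip
\emph{Places above $p$.} Write $\varphi_\nu^{\rm sm}$ and $\Phi^{\rm sm}$ for $1$ at $x_0$, and for $\varphi_\nu$ and $\Phi$ at the other points. The algebraic parts of $\varphi_\nu$ and $\Phi$ are, with $j=j(x)$,
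\[
p^j\,\delta_1\big(X^{j(1-\nu)}Y^{j(1+\nu)}\big)\qquad\text{and}\qquad p^{3j}(1\otimes w)\Phi^{\rm alg},\quad \Phi^{\rm alg}=(XY'-YX')^{2j}.
\]
Each $\fp$ therefore contributes to \eqref{toric} and \eqref{pairings} the factors
\[
z_p^\nu(x)=p^{j(x)}Z\big(\delta_1^{-1}u_x(\varphi^{\rm sm}_\nu),\theta_x^\nu\big),\qquad
b_p(x)=p^{3j(x)}\langle u_x,wu_x\rangle(\Phi^{\rm sm}).
\]
These depend neither on $K$ nor on $G$. We only need to know that they do not vanish at $x_0$.

At $x_0$ we may take $W=u_{x_0}(1)$ with $W(a(y))=\beta^{v_p(y)}1_{\Z_p}(y)$. Here $\beta=\alpha(x_0)/p^{j+1}$ has complex absolute value $p^{-1/2}$. Put $\beta'=\beta p^{-j\nu}$. Then $z_p^\nu(x_0)$ is a nonzero multiple of
\[
-\frac1{p-1}+\frac{\beta'}{1-\beta'},
\]
which is nonzero because $\beta'\ne1/p$.

For $b_p$, put $w_1=\sm0{-1}p0$. The form $\langle\cdot,w_1\cdot\rangle$ is nondegenerate on the Iwahori invariants, and $U$ is self-adjoint for it, with distinct eigenvalues. Hence $\langle W,wW\rangle=\beta^2\langle W,w_1W\rangle\neq0$.

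\smallskip
\emph{Split real places.} Write $j$ for $j(x)$. In the Whittaker model, the holomorphic generator of the relative Lie algebra cohomology is the $W_j^\vee$-valued form
\[
\omega=e^{2\pi i\tau}\,\mathrm{ev}_{(1,-\tau)}\,d\tau
\]
on the upper half-plane, extended by zero. Put $\omega^\pm=\omega\pm s\omega$. Against a character of matching sign, both have the zeta integral
\[
z_\infty^\nu(x)=2i\int_0^\infty e^{-2\pi t}(-it)^{j(1+\nu)}\,dt\neq0 .
\]

Pair two such forms using $\langle\,,\rangle$, the wedge product and $\Phi^{\rm alg}$. This pairing is alternating. Left translation by $a(-1)$ carries $s\omega$ to $-(-1)^je^{-2\pi i\bar\tau}\mathrm{ev}_{(1,-\bar\tau)}d\bar\tau$, and $\Phi^{\rm alg}$ contributes $(\tau-\bar\tau)^{2j}$. So the pairing of $\omega^+$ with $\omega^-$ is a constant times
\[
b_\infty(x)=\int_0^\infty4^j\,t^{2j+2}e^{-4\pi t}\,d^\times t .
\]
Evaluating the integrals, we find
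\begin{equation}\label{real}
\frac{(z^0_\infty)^2}{b_\infty}=\text{constant}\cdot\frac{(-1)^j\,j!^2}{(2j+1)!}.
\end{equation}

\smallskip
\emph{Compact real places.} Here $\Pi_{x,v}=W_j$, and the cohomology is generated by the identity in $W_j\otimes W_j^\vee$. Give $W_j$ the invariant form inverse to $\Phi^{\rm alg}$. The identity then pairs with itself to $2j+1$. The torus fixes $(XY)^j$, which pairs with itself to $(-1)^j/\binom{2j}j$. The ratio of the toric integral of the matrix coefficient to the pairing is therefore
\begin{equation}\label{cpt}
\text{constant}\cdot\frac{(-1)^j\,j!^2}{(2j+1)!}.
\end{equation}
It agrees with \eqref{real}, including the sign $(-1)^j$.

\smallskip
\emph{Complex places.} These occur only in (I), with $\nu=1$. Fix a generator of the cohomology of degree one for each of our two weights. We use only that its zeta integral is nonzero at critical points \cite{Hid,Sun}.

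\subsection{Whittaker periods}

In (I), the local vectors chosen above and the normalized spherical vectors define, through the Whittaker expansion, a generator $[x]^\varepsilon$ of the fiber of $\cN^\varepsilon$ at $x$.

From now on, every character $\eta$ of $\A_K^\times/K^\times$ has finite order and is trivial on $K_\fp^\times$ for all $\fp\mid p$. Its \emph{signature} is $(\eta_v(-1))_{v\text{ real}}$. By weak approximation, every signature occurs. Put
\[
L_x(K,\eta)=L^S(\tfrac12,\pi_{x,K}\otimes\eta\,\theta_x).
\]
At $x_0$ this is an absolutely convergent Euler product, because $j\ge1$, so it is nonzero. The reciprocal of an unramified Euler factor is a function on $\cC$, nonzero at $x_0$. Hence enlarging $S$ changes $L_x(K,\eta)$ only by a factor $\sim1$.

\begin{prop}\label{whittaker}
Let $K$ be admissible and let $\eta$ have signature $\varepsilon$.
\begin{enumerate}
\item The function $L_x(K,\eta)$ defines an element $P(K,\varepsilon)$ of $\mathcal G$, which depends only on $K$ and $\varepsilon$. The period of the $[x]^\varepsilon$ is $\Omega(K,\varepsilon)=y_K\,P(K,\varepsilon)$, with $y_K$ independent of $\varepsilon$.
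\item If $K$ is totally real of degree $n$ and $L(\frac12,\pi_{x_0,K}\otimes\eta)\ne0$, then
\[
L^S(\tfrac12,\pi_{x,K}\otimes\eta)\,(z_p^0z_\infty^0)^n\sim\Omega(K,\varepsilon).
\]
\item If $K$ is totally real of degree $n$, then
\[
\big[[x]^\varepsilon,[x]^{-\varepsilon}\big]\sim L^S(1,\pi_{x,K},\Ad)\,(b_pb_\infty)^n\sim\Omega(K,\varepsilon)\,\Omega(K,-\varepsilon).
\]
\end{enumerate}
\end{prop}

\begin{proof}
In \eqref{toric} take $\chi=\eta$, and take $g_v=n(b_v)$ at the tame places. Then $\cP_{\eta,\nu}([x]^\varepsilon)$ is a constant times a Hecke integral, which unfolds into local zeta integrals.

At a tame place, the local integral is the Fourier transform of $\eta\eta_0^\nu1_{\cO_v^\times}$ at $b_v$. It is independent of $x$, and we choose $b_v$ so that it is nonzero. For $\nu=1$ we obtain $L_x(K,\eta)\,y_K(x)$ up to a constant, where $y_K$ is the product of the factors above $p$ and $\infty$. This is nonzero at $x_0$, so Lemma \ref{period} gives (1). Taking $\nu=0$ gives (2).

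By the Rankin--Selberg formula, the Petersson pairing of two factorizable forms is a constant times $L^S(1,\Ad)$ times the product of the local pairings $\langle\,,\rangle$ above $S\cup\{\infty\}$. The tame pairings are constants. This proves the first relation in (3), and shows that the pairing is nonzero at $x_0$. The second relation is Lemma \ref{period}.
\end{proof}

\subsection{Change of base field}

Since $\theta_x$ comes from $\Q$, the value $L_x(K,\eta)$ is that of the Euler product of $\pi_x\otimes\theta_x$ twisted by the Artin representation $\Ind_K^\Q\eta$. Every linear relation among such induced representations thus gives a multiplicative relation among the $P(K,\varepsilon)$. We write $+$ for the trivial signature, and $\varepsilon^v$ for $\varepsilon$ with the sign at $v$ reversed.

\begin{lem}\label{factor}
Let $K\subset\widetilde F$, let $v$ be a real place of $K$, and suppose $\varepsilon_v=1$. Then
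\[
Q(K,v)=P(K,\varepsilon)/P(K,\varepsilon^v)
\]
does not depend on the other signs of $\varepsilon$.
\end{lem}

\begin{proof}
Let $v'\ne v$ be another real place. Choose an admissible quadratic extension $K'/K$ which is complex exactly above $v$ and $v'$. The signatures $\varepsilon$ and $\varepsilon^v$ induce the same signature $\varepsilon'$ on $K'$. Therefore
\[
P(K,\varepsilon)\,P(K,\varepsilon^{vv'})=P(K',\varepsilon')=P(K,\varepsilon^v)\,P(K,\varepsilon^{v'}).\qedhere
\]
\end{proof}

\begin{lem}\label{cyclic}
Let $K\subset L\subset\widetilde F$, with $L/K$ cyclic of prime degree $\ell$, and let $v'\mid v$ be real places. Then $Q(L,v')^\ell=Q(K,v)^\ell$. If $\ell=2$, then $Q(L,v')=Q(K,v)$.
\end{lem}

\begin{proof}
Conjugate characters of $L$ have the same induction, so $Q(L,v')$ is the same for all $v'\mid v$. Let $\eta$ be a character of $K$ of signature $+^v$. We have
\[
\Ind_L^K(1-\eta|_L)=\sum_\chi(\chi-\chi\eta),
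\]
where $\chi$ runs over the characters of $\Gal(L/K)$. These have signature $+$. With Lemma \ref{factor}, this gives the first assertion.

Let $\ell=2$. Choose $\beta\in L^\times$ negative at $v'$, positive at the other real places, and a square above $p$. Require also that its norm $\beta\bar\beta$ has odd valuation at some prime of $K$ not dividing $Np$. Then $L'=K(\sqrt{\beta\bar\beta})$ is admissible, and is complex exactly above $v$.

The extension $K(\sqrt\beta,\sqrt{\bar\beta})/K$ is dihedral of order $8$. It is split above $p$ and above every real place other than $v$. Its irreducible representation of dimension two is induced from the character of $L(\sqrt\beta)/L$, which has signature $+^{v'}$. It is also induced from a character of $L'$, which must have signature $+$. Hence
\[
P(L,+^{v'})=P(L',+)=P(K,+)\,P(K,+^v).
\]
Since $P(L,+)=P(K,+)^2$, the second assertion follows.
\end{proof}

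\begin{prop}\label{artin}
We have $Q(F,v_0)^m=Q(\Q,\infty)^m$.
\end{prop}

\begin{proof}
By Galois symmetry, $\widetilde Q=Q(\widetilde F,v)$ does not depend on $v$. If $\Gal(\widetilde F/K)$ is nilpotent, Lemma \ref{cyclic} gives $Q(K,v)^m=\widetilde Q^m$ for every $v$.

Now let $K\subset\widetilde F$ be arbitrary. By Brauer's theorem, $1=\sum_in_i\Ind_{K_i}^K\chi_i$, where each $\Gal(\widetilde F/K_i)$ is nilpotent and $\chi_i$ is a character of it. Multiply this identity by $1-\eta$, where $\eta$ has signature $+^v$. By Lemma \ref{factor},
\[
Q(K,v)=\prod_i\prod_{v'\mid v}Q(K_i,v')^{n_i}.
\]
Since $\sum n_i[K_i:K]=1$, we get $Q(K,v)^m=\widetilde Q^m$. Apply this to $K=F$ and to $K=\Q$.
\end{proof}

\subsection{The Galois action}

By irreducibility we can fix $\sigma\in\Gal(\overline\Q/F)$ with $c(\pi_{x_0},\sigma)\neq0$. Then $c_B(\pi_{x_0},\sigma)\neq0$ as well, by \eqref{defA}.

\begin{prop}\label{modular}
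We have $c(\pi_x,\sigma)\sim Q(\Q,\infty)$.
\end{prop}

\begin{proof}
Take $K=\Q$ in (I). The classes $[x]^\pm$ are the tensor products of a basis $e^\pm$, as in Section \ref{invariant}, with one common vector at the finite places. Since $[x]^+$ pairs to zero with itself,
\[
\big[\sigma[x]^+,[x]^+\big]=c(\pi_x,\sigma)\,\big[[x]^-,[x]^+\big].
\]
Both sides are nonzero at $x_0$. By \eqref{pairings} and Lemma \ref{period}, the left side is $\sim\Omega(\Q,+)^2$. Now apply parts (1) and (3) of Proposition \ref{whittaker}.
\end{proof}

On the Shimura curve we need a torus with a nonvanishing period. Put $\Pi=\pi_{x_0,F}$. For a local character $\eta$ with $\eta^2=1$, put $\epsilon_v(\eta)=\eta(-1)\,\epsilon(\frac12,\Pi_v\otimes\eta)$. This sign equals $1$ at finite places not dividing $N$. It takes both values if $\Pi_v$ is square-integrable \cite{Wal91}.

We prescribe local characters $\eta_{1,v},\eta_{2,v}$ of order at most two. At each place where $B$ ramifies, we choose them with $\epsilon_v(\eta_{1,v})=-\epsilon_v(\eta_{2,v})$. At $v_0$, above $p$, and at the remaining places dividing $N$, we take both to be trivial.

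The algebra $B$ ramifies at a positive even number of places, so the two resulting global root numbers are equal. Exchanging $\eta_{1,v}$ and $\eta_{2,v}$ at one such place, if necessary, makes both of them $1$. By \cite[Theorem B]{FH}, there are then global quadratic characters $\eta_1,\eta_2$ with these local components and with
\[
L(\tfrac12,\Pi\otimes\eta_1)\,L(\tfrac12,\Pi\otimes\eta_2)\ne0 .
\]
Their signatures $\varepsilon_1,\varepsilon_2$ are positive at $v_0$ and opposite at the other real places. In other words, $-\varepsilon_1=\varepsilon_2^{v_0}$.

Let $F'/F$ be the quadratic extension attached to $\eta_1\eta_2$. It embeds in $B$. Put $T=F'^\times/F^\times$ and $\chi=\eta_1\circ\mathrm N_{F'/F}$. By Tunnell and Saito \cite{Tun,Sai}, the condition $\epsilon_v(\eta_1)\epsilon_v(\eta_2)=-1$ says that $\chi_v$ occurs in $\pi^B_{x_0,v}$ wherever $B$ ramifies. So the localizations of $(T,\chi)$ satisfy the requirements of Section \ref{bundles}. Outside $S$, we choose the level to contain the maximal compact subgroup of $T$.

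Factor the Petersson pairing on $\pi^B_x$ into local pairings. Waldspurger's formula \cite{Wal85}, in the form of \cite[Theorem 1.4]{YZZ}, states that
\begin{equation}\label{wald}
\Big(\int_{T(F)\backslash T(\A_F)}\phi\,\chi\Big)^2=\text{constant}\cdot\mathcal L(x)\prod_{v\mid S,\infty}\int_{T_v}\langle t\phi_v,\phi_v\rangle\,\chi_v(t)\,dt .
\end{equation}
Here $\phi=\otimes\phi_v$ is spherical outside $S$, with $\langle\phi_v,\phi_v\rangle=1$ there, and
\[
\mathcal L(x)=\frac{L^S(\frac12,\pi_{x,F}\otimes\eta_1)\,L^S(\frac12,\pi_{x,F}\otimes\eta_2)}{L^S(1,\pi_{x,F},\Ad)} .
\]

\begin{prop}\label{shimura}
We have $c_B(\pi_x,\sigma)\sim Q(F,v_0)$.
\end{prop}

\begin{proof}
Identify $\pi_x^B$ with the tensor product of our local models, in such a way that the Petersson pairing is the product of the local pairings. In (II), define classes $[x]_B^\pm$ using $\omega^\pm$ at $v_0$, the identity at the other real places, $u_x$ above $p$, and normalized spherical vectors outside $S$. At each tame place, use a generator $\phi_v$ of the chosen line with $\langle\phi_v,\phi_v\rangle=1$.

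We apply \eqref{wald} to $\cP_{\chi,0}([x]_B^+)$. At a tame place the local integral is the volume of $\cO_v^\times$ or of $T_v$, hence a constant. By \eqref{split}, the places above $p$ contribute $(z_p^0)^{2d}$, and $v_0$ contributes $(z_\infty^0)^2$. Here the real splitting at $v_0$ may differ from the splitting obtained through $\iota$, but only by an element which normalizes the diagonal torus. Such an element fixes $\Phi^{\rm alg}$, and fixes $(XY)^j$ up to a sign which disappears in the square. All the factors are nonzero at $x_0$.

The pairing $\big[[x]_B^-,[x]_B^+\big]$ is a constant times $b_p^d\,b_\infty\,(2j(x)+1)^{d-1}$, and it is nonzero at $x_0$. As in Proposition \ref{modular}, Lemma \ref{period} gives
\[
c_B(\pi_x,\sigma)\,\big[[x]_B^-,[x]_B^+\big]=\big[\sigma[x]_B^+,[x]_B^+\big]\sim\cP_{\chi,0}([x]_B^+)^2 .
\]
Since \eqref{cpt} agrees with \eqref{real}, we conclude that
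\[
c_B(\pi_x,\sigma)\sim\mathcal L(x)\left(\frac{(z_p^0z_\infty^0)^2}{b_pb_\infty}\right)^{d}.
\]
By Proposition \ref{whittaker}, the right side has class
\[
\frac{\Omega(F,\varepsilon_1)\,\Omega(F,\varepsilon_2)}{\Omega(F,\varepsilon_1)\,\Omega(F,-\varepsilon_1)}=\frac{P(F,\varepsilon_2)}{P(F,\varepsilon_2^{v_0})}=Q(F,v_0).\qedhere
\]
\end{proof}

Together with \eqref{defA}, Propositions \ref{artin}, \ref{modular} and \ref{shimura} show that $A(\pi_x)^m\sim1$. By Lemma \ref{faltings}, $A(\pi_{x_i})=1$ for $i\ge1$. Lemma \ref{identity} now yields the following.

\begin{thm}\label{root}
Let $\pi$ be the representation attached to $f$. If $p\nmid2N$ is unramified in $E$ and totally split in $F$, then $A(\pi)^m=1$ for every isomorphism $\iota:\overline\Q_p\to\C$.
\end{thm}

\section{Application: Galois invariant Hodge classes}\label{application}

\subsection{Descent to the Hecke field}

We now let $p$ and $\iota$ vary. Write $V=V^+\oplus V^-$ for the eigenspaces of $s$.

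\begin{thm}\label{main}
Let $f$ be a newform of even weight $k\ge4$ on $\Gamma_0(N)$, with Hecke field $E$. Let $F\subset\R$ be totally real. Let $B$ be a quaternion algebra over $F$, split at the given real place and at no other, to which the base change of $f$ transfers. Let $m$ be the product of the odd primes dividing $[\widetilde F:\Q]$.

There is an isomorphism of $E$-Hodge structures $\xi:V\to V_B$ with the following properties. Let $p\nmid2N$ be unramified in $E$ and totally split in $F$, and let $\lambda\mid p$ be a prime of $E$.
\begin{enumerate}
\item There is an $m$-th root of unity $\zeta_\lambda\in E_\lambda$ such that the map equal to $\xi$ on $V^+\otimes E_\lambda$ and to $\zeta_\lambda\xi$ on $V^-\otimes E_\lambda$ commutes with $\Gal(\overline\Q/F)$.
\item If $\mathrm N\lambda-1$ is prime to $m$, then $\xi\otimes E_\lambda$ commutes with $\Gal(\overline\Q/F)$.
\end{enumerate}
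The primes $p$ for which (2) applies to every $\lambda\mid p$ have positive density.
\end{thm}

\begin{proof}
Choose $E$-bases $v^\pm$ of $V^\pm$ and $v_B^\pm$ of $V_B^\pm$. Scale the Galois isomorphism at $\lambda$ so that $v^+\mapsto v_B^+$ and $v^-\mapsto g_\lambda v_B^-$, with $g_\lambda\in E_\lambda^\times$.

The field $E$ is totally real. At an embedding $\vartheta:E\to\R$, the holomorphic lines are spanned by $v^++tv^-$ and $v_B^++t_Bv_B^-$. Since $s$ carries each line to its complex conjugate, $t$ and $t_B$ are purely imaginary. Hence $h_\vartheta=t_B/t$ is real.

Let $\iota:\overline{E_\lambda}\to\C$ be an isomorphism extending $\vartheta$. The invariant $A$ of the conjugate form $f^\vartheta$ is $\iota(g_\lambda)/h_\vartheta$. Theorem \ref{root} gives
\[
\iota(g_\lambda^m)=h_\vartheta^m .
\]
The right side does not depend on $\iota$. So $g_\lambda^m$ is fixed by every field automorphism of $\overline{E_\lambda}$ over $E$, and is an element $u$ of $E$. This element satisfies $\vartheta(u)=h_\vartheta^m$ for all $\vartheta$. In particular it does not depend on $\lambda$.

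Put $E'=E\widetilde F$. A prime of $E'$ of degree one, unramified over $\Q$, lies above a prime $p$ which splits in $\widetilde F$. Thus $u$ is an $m$-th power modulo almost all primes of $E'$ of degree one. For a prime $\ell\mid m$, Chebotarev's theorem shows that $X^\ell-u$ is reducible over $E'$, so it has a root there. Since $m$ is squarefree, $u=r^m$ for some $r\in E'$.

The extension $E'/E$ is Galois and totally real, and $m$ is odd. So $r$ is the only $m$-th root of $u$ in $E'$, and $r\in E$. Uniqueness of real $m$-th roots also gives $\vartheta(r)=h_\vartheta$ for every $\vartheta$.

Define $\xi(v^+)=v_B^+$ and $\xi(v^-)=rv_B^-$. This map preserves the Hodge lines at every embedding. Statement (1) holds with $\zeta_\lambda=g_\lambda/r$. The field $E_\lambda$ is unramified over $\Q_p$ and $p$ is odd, so it contains exactly $\mathrm N\lambda-1$ roots of unity. This gives (2).

Finally, consider the primes $p$ whose Frobenius in the Galois closure of $E'(\mu_m)$ is complex conjugation. They split in $E$ and $F$, and satisfy $p\equiv-1\pmod m$. So (2) applies to almost all of them.
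\end{proof}

Through Poincar\'e duality, $\xi$ is a Hodge class in $V\otimes_EV_B(1)$. This space is a direct summand of the $H^2$ of the product of the two curves, with coefficients. For forms without complex multiplication, this class also accounts for all the Tate classes in tensor powers.

\begin{cor}
Suppose that $f$ does not have complex multiplication, and let $\lambda$ be as in Theorem \ref{main}(2). Let $a+b=2n$. Every class in $(V^{\otimes a}\otimes V_B^{\otimes b})(n)\otimes E_\lambda$ which is fixed by an open subgroup of $\Gal(\overline\Q/F)$ is an $E_\lambda$-linear combination of Hodge classes. Here the tensor products are over $E$.
\end{cor}

\begin{proof}
Using $\xi$, we may assume $b=0$. The Zariski closure of the image of an open subgroup in $\mathrm{GL}(V\otimes E_\lambda)$ contains $\mathrm{SL}_2$ \cite{Rib}. The invariants of $\mathrm{SL}_2$ in $V^{\otimes2n}$ are spanned by the permutations of the $n$-th tensor power of the polarization, and these are Hodge classes.
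\end{proof}

\subsection{Final remarks}\label{remarks}

The Tate conjecture predicts that $\xi$ is Galois invariant at every prime. Our result falls short of this in two places.

First, the splitting of $p$ is essential to Lemma \ref{control}. At a prime of higher degree, the slope of the base change is multiplied by that degree, and $x_0$ may leave the range of the control theorem.

Second, Lemma \ref{cyclic} compares only $\ell$-th powers when $\ell$ is odd. This is the only source of $\zeta_\lambda$. When $[\widetilde F:\Q]$ is a power of two we have $m=1$, and $\xi$ is Galois invariant at almost all primes which split in $F$.

We also make no claim about the algebraic de Rham realization of $\xi$. In particular, we do not show that $\xi$ is an absolute Hodge class.

\end{document}
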